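\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A sharp Fourier restriction theorem for nonlinear Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Gibbs measure on a nonlinear analytic Cantor set satisfies the $L^2$-Fourier restriction estimate in the largest open range allowed by its Frostman exponent. This determines the exact range for Hausdorff measure on continued fraction Cantor sets and on limit sets of Fuchsian Schottky groups.
\end{abstract}
\maketitle

\section*{Introduction}
Put $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\int e(-x\xi)f(x)dx$. Given a compactly supported probability measure $\mu$ on $\R$, the restriction problem asks for which $1\le p,q<\infty$ one has
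\begin{equation}\label{restriction}
\|\hat f\|_{L^q(\mu)}\lesssim\|f\|_{L^p(\R)},\quad\forall f\in\mathcal S(\R).
\end{equation}
Testing on bump functions shows that \eqref{restriction} forces the Frostman condition
\begin{equation}\label{frostman}
\mu(B(x,r))\lesssim r^\alpha,\quad\forall x\in\R,\ r>0
\end{equation}
with $\alpha=q/p'$. So if $\alpha$ is the best exponent in \eqref{frostman}, the most one can hope for when $q=2$ is the range $p'\ge2/\alpha$.

Suppose that \eqref{frostman} holds with $0<\alpha<1$ and that $|\hat\mu(\xi)|^2\lesssim|\xi|^{-\beta}$. The theorem of Mockenhaupt \cite{Mo}, Mitsis \cite{Mi} and Bak and Seeger \cite{BS} then gives \eqref{restriction} for $q=2$ and $p'\ge2+4(1-\alpha)/\beta$. In general this cannot be improved \cite{HL}, and on a set of dimension $\alpha$ it never goes below $p'=4/\alpha-2$. Chen \cite{Ch} showed that $\mu^{*n}\in L^\infty$ implies the range $p'\ge2n$, which is optimal for certain measures of dimension $1/2$ constructed by K\"orner. Optimal examples in further dimensions were found by Chen and Seeger \cite{CS} and by Shmerkin and Suomala \cite{ShS}, and \L aba and Wang \cite{LW} reached $p'>2/\alpha$ for every $\alpha$. All of these measures are specially constructed, with probabilistic input. Other sufficient conditions for \eqref{restriction} are given in \cite{CFO1}, \cite{CFO2}, \cite{Li}.

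Much less is known about the Cantor sets that arise in number theory and dynamics. When the dynamics is nonlinear, the natural measures have power Fourier decay \cite{Ka}, \cite{JS}, \cite{BD}, \cite{SS}, \cite{LS}, and so they satisfy \eqref{restriction} in some nontrivial range. We show that they satisfy it in the optimal range.

Let $\{I_b\}$ be a finite family of at least two disjoint compact intervals, and let $T$ be real analytic near each $I_b$. Assume that each $T(I_b)$ either contains or misses each $I_{b'}$, that the resulting transition matrix is primitive, and that $|(T^n)'|\gtrsim\lambda_0^n$ wherever $T^n$ is defined, with $\lambda_0>1$. The set $K$ of points whose orbits stay in $\bigcup I_b$ is an \emph{analytic Cantor set}. A \emph{Gibbs measure} on $K$ is the equilibrium state of a H\"older potential.

All words below are admissible for the transition matrix. A word $u=b_0\dots b_n$ determines an inverse branch $f_u:I_{b_n}\to I_{b_0}$ of $T^n$. We put $I_u=f_u(I_{b_n})$ and $H_u=f_u''/f_u'$. If $u$ is infinite to the left, the functions $H_w$ converge as $w$ runs through the suffixes of $u$, and we call the limit $H_u$. We say that $K$ is \emph{nonlinear} if
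\begin{equation}\label{N}
H_u\not\equiv H_{\tilde u}\quad\text{for all distinct left-infinite $u,\tilde u$ with the same last letter.}
\end{equation}

\begin{theorem}\label{main}
Let $\mu$ be a Gibbs measure on a nonlinear analytic Cantor set, and suppose that \eqref{frostman} holds with $0<\alpha<1$. Then \eqref{restriction} holds whenever
$$p'>\frac{\max(2,q)}{\alpha}.$$
\end{theorem}

\begin{corollary}\label{cor}
Let $K$ be a nonlinear analytic Cantor set of dimension $s$, for instance
\begin{enumerate}
\item[(a)] the set of irrationals in $(0,1)$ whose partial quotients lie in a given finite set with at least two elements, or
\item[(b)] the limit set $K\subset\R$ of a nonelementary Fuchsian Schottky group.
\end{enumerate}
Let $\mu$ be the normalized $s$-dimensional Hausdorff measure on $K$. Then \eqref{restriction} holds with $q=2$ if and only if $1\le p<\frac2{2-s}$.
\end{corollary}

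\noindent{\it Remarks.}
(i) For $q\ge2$ and every Gibbs measure, Theorem \ref{main} is sharp up to the endpoint, because \eqref{frostman} is necessary. For the measures in Corollary \ref{cor} it determines all pairs $(p,q)$ except those with $q>2$ and $p'=q/s$ (see Proposition \ref{sharp}). In case (b), $\mu$ is comparable to the Patterson--Sullivan measure.

(ii) For the partial quotients $\{1,2\}$ one has $s=0.5312\ldots$, and the range is $p<1.3617\ldots$. Even the best conceivable Fourier decay would give only $p\le1.220\ldots$ through \cite{BS}, and the theorem of \cite{Ch} with $n\ge2$ does not go beyond $p=4/3$.

(iii) Some nonlinearity is needed. The middle-third Cantor measure has no Fourier decay, so it satisfies \eqref{restriction} only for $p=1$. Condition \eqref{N} is a form of the separation condition that B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} introduced in order to show that exponential separation is generic among analytic iterated function systems.

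(iv) The main step is a local estimate at the critical exponent, Theorem \ref{local} below. We suppose that it fails by a power $R^\Gamma$ and study the singular values of nearly maximal size. A fourth moment computation shows that, for most dilates of the measure, these singular values have less Hilbert--Schmidt mass than submultiplicativity predicts. By \eqref{N}, many different dilates occur among the small pieces of $\mu$. The gain can therefore be iterated until no such singular values remain.

(v) Several ingredients have precedents. The splitting of scales is that of \cite{LW} and \cite{DJ}. Contradicting a non-optimal exponent by smoothing under convolution is the strategy of Hochman \cite{Ho} and Shmerkin \cite{Sh}, and Lemma \ref{smoothing} is modelled on Hochman's treatment of convolution powers. The use of nonlinearity to produce many dilates comes from the work on Fourier decay \cite{Ka}, \cite{BD}.

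\section*{Preliminaries}
Implicit constants may depend on $T,\mu,\alpha$ and on auxiliary exponents such as $\eps,\delta,\gamma$. They never depend on scales, words or sets of frequencies. The scales $R,R_i,S,S_l$ are powers of two. A \emph{set at scale $R$} is a nonempty subset of $\Z\cap[0,R)$.

If $u$ ends with the first letter of $v$, we write $uv$ for the word obtained by gluing them along that letter, so that $f_{uv}=f_u\circ f_v$. Put $m_u=\mu(I_u)$ and $\mu_b=\mu|_{I_b}$. We use the standard bounded distortion and Gibbs properties (cf. \cite{Bo}, \cite{PT}). If $u$ ends with $b$, then $f_u$ extends holomorphically to a fixed neighborhood of $I_b$, on which $|f_u'|\approx|I_u|$. The length $|I_u|$ decays exponentially in the length of $u$, and appending one letter multiplies it by at least some $c_0\in(0,1)$. Moreover
\begin{equation}\label{gibbs}
\mu|_{I_u}=(f_u)_*(\varrho_u\mu_b),\qquad\varrho_u\approx m_u,
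\end{equation}
where the functions $\log\varrho_u$ are uniformly H\"older on $K\cap I_b$.

Call two distinct finite words \emph{companions} if they have the same length, the same last letter and the same first $n_0$ letters. The constant $n_0$ is fixed by the next lemma, which contains our only use of \eqref{N}.

\begin{lemma}\label{geometry}
There are $n_0$ and $\sigma\in(0,1]$ with the following property. Let $u,\tilde u$ be companions with longest common suffix $w$. Let $\psi=\log|f_u'/f_{\tilde u}'|+c$ with $c\in\R$, and let $d=\|\psi\|_\infty$. Then
$$\|\psi'\|_\infty\lesssim d,\qquad d\gtrsim|I_w|^{1/\sigma},$$
and for every $t>0$ the set $\{|\psi|\le td\}$ is covered by $O(1)$ intervals of length $t^\sigma$.
\end{lemma}

\begin{proof}
We have $H_{uw}=(H_u\circ f_w)f_w'+H_w$. By Cauchy's estimates the $H_u$ are bounded in every $C^k$, and
\begin{equation}\label{suffix}
\|H_{uw}-H_w\|_{C^k}\lesssim_k|I_w|.
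\end{equation}
Consider the pairs of left-infinite words $u_0,\tilde u_0$ with equal last letters and different penultimate letters. They form a compact set, on which $H=H_{u_0}-H_{\tilde u_0}$ varies continuously in every $C^k$. Each $H$ is analytic and nonzero. By compactness there is $k$ such that $\max_{i\le k}|H^{(i)}|\gtrsim1$ everywhere. By \eqref{suffix}, this remains true for finite $u_0,\tilde u_0$ with at least $n_0$ letters, if $n_0$ is large.

Write $u=u_0w$ and $\tilde u=\tilde u_0w$. Then $\psi=\Psi\circ f_w$, where $\Psi'=H$ is as above. Let $G$ be $\Psi$ composed with an affine map from $[0,1]$ onto $I_w$. At every $z\in[0,1]$,
$$\max_{i\le k+1}|G^{(i)}(z)|\gtrsim|I_w|^{k+1}\gtrsim\|G^{(k+2)}\|_\infty.$$
By Taylor's formula the left side is therefore comparable to $M=\|G\|_{C^{k+2}}$. Hence $[0,1]$ splits into $O(1)$ intervals, on each of which one derivative of order at most $k+1$ has size $\gtrsim M$. Rolle's theorem and the usual sublevel set estimate show that $\{|G|\le tM\}$ is covered by $O(1)$ intervals of length $t^{1/(k+1)}$. Taking $t$ to be a small constant gives $d\approx M$. The lemma follows with $\sigma=1/(k+1)$.
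\end{proof}

A \emph{chart} is a map $g=\lambda f_u+c$ on $I_b$, where $u$ ends with $b$ and $c_0/4\le|g(I_b)|\le1$. For a finite compactly supported measure $\omega$ on $\R$, define
$$A(g,\omega):L^2(\mu_b)\to L^2(\omega),\qquad A(g,\omega)f(\xi)=\int e(g(x)\xi)f(x)d\mu_b(x),$$
and put $\Lambda(g,\omega)=\|A(g,\omega)\|^2$. As a function of $\omega$, $\Lambda$ is monotone, homogeneous, subadditive and translation invariant. We identify a function $W\ge0$ on $\Z$ with the measure $\sum W(n)\delta_n$, and a subset of $\Z$ with its counting measure. Put
$$\theta=(1-\alpha)/2,\qquad\|W\|_*=\|W\|_{\ell^{1/(1-\alpha)}}.$$

\begin{theorem}\label{local}
Under the hypotheses of Theorem \ref{main}, for every $\eps>0$, every chart $g$ and every set $Y$ at scale $R$,
$$\|A(g,Y)\|\lesssim R^\eps|Y|^\theta.$$
\end{theorem}

We next explain how to separate two ranges of scales. Suppose that the kernel of an operator is multiplied by $e(F(x)G(\xi))$, with $F,G$ real and $\|F\|_\infty\|G\|_\infty\lesssim1$. This preserves the Hilbert--Schmidt norm, and it changes the operator norm by a bounded factor, as one sees by expanding the exponential. We write $A\simeq A'$ if $A,A'$ are related by boundedly many steps of this kind or of the following kinds: multiplying by a unimodular function of $\xi$, and composing on the right with a co-isometry or with a uniformly bounded map that has a uniformly bounded inverse.

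Let $\mathcal P(g,R)$ consist of the words $v$ that start with $b$ and are minimal subject to $|g(I_v)|\le1/(2R)$. The corresponding $I_v$ are disjoint, cover $K\cap I_b$, and have length $\approx1/R$. In particular $m_v\lesssim R^{-\alpha}$. Each
$$g_v=R\,g\circ f_v$$
is a chart. For large $R$ its image has length in $[c_0/2,1/2]$. Fix points $x_v\in K\cap I_v$, and let $U(\omega):\ell^2(\mathcal P(g,R))\to L^2(\omega)$ have kernel $m_v^{1/2}e(g(x_v)\xi)$. Composing with the co-isometry $f\mapsto(m_v^{-1/2}\int_{I_v}fd\mu)_v$, we see that
\begin{equation}\label{discrete}
U(\omega)\simeq A(g,\omega)\quad\text{if }\operatorname{diam}\operatorname{supp}\omega\lesssim R.
\end{equation}
For $x=f_v(y)$ and any $\xi_0$ we have
\begin{equation}\label{split}
g(x)\xi=g(x_v)(\xi-\xi_0)+g_v(y)\,\xi_0/R+(g(x)-g(x_v))(\xi-\xi_0).
\end{equation}
By \eqref{gibbs}, the map $f\mapsto(F_v)_v$, $F_v=m_v^{-1/2}\varrho_v\,f\circ f_v$, is invertible and satisfies $\sum\|F_v\|_2^2\approx\|f\|_2^2$.

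\begin{lemma}\label{product}
Let $\omega=\sum_i\omega_i$ be a finite sum, with $\omega_i$ supported within $O(R)$ of $\xi_i$. Then
$$\Lambda(g,\omega)\lesssim\max_{v\in\mathcal P(g,R)}\Lambda\Big(g_v,\sum_i\Lambda(g,\omega_i)\delta_{\xi_i/R}\Big).$$
\end{lemma}

\begin{proof}
Regard the target space as $\bigoplus L^2(\omega_i)$, and use \eqref{split} with $\xi_0=\xi_i$ on the $i$th summand. The last term of \eqref{split} may be dropped. By \eqref{discrete}, the squared norm of the image of $f$ is then
$$\lesssim\sum_i\Lambda(g,\omega_i)\sum_v\Big|\int e(g_v(y)\xi_i/R)F_v(y)d\mu(y)\Big|^2.$$
Now sum in $i$ first.
\end{proof}

\section*{Proof of Theorem \ref{local}}
Let $\Gamma$ be the least number such that, for every $\eps>0$,
\begin{equation}\label{Gamma}
\|A(g,Y)\|\lesssim R^{\Gamma+\eps}|Y|^\theta
\end{equation}
for all $R$, all charts $g$ and all sets $Y$ at scale $R$. Clearly $0\le\Gamma\le\alpha/2$. Splitting $W$ into dyadic level sets gives
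\begin{equation}\label{weighted}
\Lambda(g,W)\lesssim R^{2\Gamma+\eps}\|W\|_*\quad\text{for }W\ge0\text{ on }\Z\cap[0,R).
\end{equation}
We assume that $\Gamma>0$ and derive a contradiction.

\subsection*{Smoothing by convolution powers}
Write $\nu_\tau$ for the image of a measure $\nu$ under $t\mapsto\tau t$.

\begin{lemma}\label{smoothing}
For every $\delta\in(0,1)$ there are $c>0$ and $j\in\mathbb N$ such that the following holds for large $R$. Every $1$-separated set $\mathcal L\subset\R$ with diameter at most $R$ and $|\mathcal L|\ge R^\delta$ carries a probability measure $\nu$ such that
$$\Lambda(g,Y*\nu_\tau^{*j})\lesssim R^{2\Gamma-c}|Y|^{2\theta}$$
for all charts $g$, all sets $Y$ at scale $R$, and all $R^{-\delta/4}\le|\tau|\le1$.
\end{lemma}

\begin{proof}
Fix a power of two $L\ge2^{8/\delta}$ and put $\eps=\Gamma\delta/18$. Let $J\ge2L$ be a power of two, to be chosen later, and put $j=J^2$.

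\emph{Step 1: one scale.} Let $\pi$ be the law of $\sum_{k\le j}\zeta_kd_k$, where $1\le|d_k|\le2L$ and the $\zeta_k$ are independent and uniform on $\{0,1\}$. We claim that for $S\ge J$ and $W\ge0$ on $\Z\cap[0,S)$,
\begin{equation}\label{onescale}
\Lambda(g,W*\pi)\lesssim(J^{-2\Gamma}\log J)\,S^{2\Gamma+\eps}\|W\|_*,
\end{equation}
with a constant independent of $J$.

First suppose that $\omega$ lives on an interval of length $2J$ and gives mass at most $1$ to each unit interval. Then
\begin{equation}\label{flat}
\Lambda(g,\omega)\lesssim J^{1-\alpha}.
\end{equation}
Indeed, we may assume $|g|\le1$. For $F(\xi)=\int e(g(x)\xi)f(x)d\mu_b(x)$ we have $\int|F|^2d\omega\lesssim\int_I(|F|^2+|F'|^2)$, where $|I|\lesssim J$. Insert a smooth majorant of $1_I$ and expand the squares. Schur's test for the kernel $J(1+J|x-x'|)^{-2}$, together with \eqref{frostman}, gives \eqref{flat}.

Now cut $\pi$ into its restrictions $\pi_k$, $k\in\Z$, to consecutive intervals of length $J$, numbered from the mean of $\pi$. Let $\kappa_k$ be the largest $\pi_k$-mass of a unit interval. The Littlewood--Offord inequality \cite{Er} gives $\kappa_k\lesssim j^{-1/2}=J^{-1}$. Hoeffding's inequality gives $\kappa_k\lesssim e^{-c'k^2}$ with $c'=c'(L)>0$. Thus $\sum\kappa_k\lesssim J^{-1}\log J$.

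For $Q=[nJ,(n+1)J)$, H\"older's inequality gives $\|W1_Q\|_1\le J^\alpha\|W1_Q\|_*$. So by \eqref{flat},
$$\Lambda(g,(W1_Q)*\pi_k)\lesssim J\kappa_k\|W1_Q\|_*.$$
Lemma \ref{product} at scale $J$ and \eqref{weighted} now give $\Lambda(g,W*\pi_k)\lesssim J\kappa_k(S/J)^{2\Gamma+\eps}\|W\|_*$. Summing in $k$ proves \eqref{onescale}.

\emph{Step 2: the choice of $\nu$.} We may assume $\mathcal L\subset[0,R]$. Consider the intervals $[kL^l,(k+1)L^l)$ for $l=1,\dots,l_1$, where $l_1$ is least with $L^{l_1}>R$. For each $l$ in increasing order, we keep either the points whose level $l$ interval has at least three occupied children, or all the other points, whichever are more numerous. Call $l$ rich in the first case. Later deletions remove only whole level $l$ intervals. If there are $l_2$ rich levels, then $R^\delta\le4^{l_1}L^{l_2}$, and so $l_2\ge\frac{3\delta}4\log_LR-O(1)$.

Retain only the rich levels with $R^{\delta/4}\le L^{l-1}\le R/J^3$, and among them select every $\lceil3\log_LJ\rceil$th one. The number $M$ of selected levels satisfies $J^M\ge R^{\delta/9}$ for large $R$. Descend the tree, choosing two nonadjacent occupied children at the selected levels and one occupied child at the others. Let $\nu$ be uniform on the resulting $2^M$ points.

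Fix $\tau$. Then $\nu_\tau$ is uniform on points $t_{\mathbf i}$, $\mathbf i\in\{0,1\}^M$, with the following property. There are powers of two $1\le S_1<\dots<S_{M+1}=R$, with $S_{l+1}\ge J^3S_l$, such that
$$S_l\le|t_{\mathbf i}-t_{\mathbf i'}|\le2LS_l$$
whenever $l$ is the largest index at which $\mathbf i$ and $\mathbf i'$ differ.

\emph{Step 3: iteration.} Let $\mathbf i^1,\dots,\mathbf i^j$ be independent and uniform. Let $\omega$ be the law of $\sum_kt_{\mathbf i^k}$, conditioned on all digits of index at least $l$. Its support is a point if $l=1$, and otherwise has diameter at most $2LjS_{l-1}\le S_l$. Let $\Theta_l$ be the best constant in
$$\Lambda(g,W*\omega)\le\Theta_l\|W\|_*,$$
over all such $\omega$, all charts $g$ and all $W\ge0$ on $\Z\cap[0,S_l)$. By \eqref{weighted}, $\Theta_1\lesssim S_1^{2\Gamma+\eps}$.

A conditional law $\omega$ at level $l+1$ is the average of laws $\omega_\zeta$ at level $l$, where $\zeta\in\{0,1\}^j$ lists the digits of index $l$. The support of $\omega_\zeta$ contains $z+S_l\sum\zeta_kd_k$, where $z$ and the $d_k$ are independent of $\zeta$ and $1\le|d_k|\le2L$. Given $W$ on $\Z\cap[0,S_{l+1})$, let $W_n$ be its restriction to $[nS_l,(n+1)S_l)$, and put $W'(n)=\|W_n\|_*$. Lemma \ref{product} at scale $S_l$, applied to the pieces $2^{-j}W_n*\omega_\zeta$, gives
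$$\Lambda(g,W*\omega)\lesssim\Theta_l\max_v\Lambda(g_v,W'*\pi).$$
Since $\|W'\|_*=\|W\|_*$, \eqref{onescale} yields
$$\Theta_{l+1}\le C(J^{-2\Gamma}\log J)(S_{l+1}/S_l)^{2\Gamma+\eps}\Theta_l,$$
with $C$ independent of $J$. Choose $J$ so that $C\log J\le J^\Gamma$. Then $\Theta_{M+1}\lesssim J^{-\Gamma M}R^{2\Gamma+\eps}\le R^{2\Gamma-\Gamma\delta/18}$.
\end{proof}

\subsection*{The large singular values}
Let $Y$ be a set at scale $R$, let $A$ map into $\ell^2(Y)$, and let $\gamma>0$. Define
$$h_\gamma(A)=|Y|^{-1}\inf\big\{\|A_1\|_{\HS}^2:\ \|A-A_1\|\le R^{\Gamma-\gamma}|Y|^\theta\big\},$$
and write $h_\gamma(g,Y)=h_\gamma(A(g,Y))$. The scale is always the one attached to $Y$. An upper bound for $h_\gamma$ remains valid when $\gamma$ is decreased. If $A\simeq A'$, then $h_{\gamma/2}(A)\lesssim h_\gamma(A')$ for large $R$.

Call $a\in\R$ \emph{attainable} if there is $\gamma>0$ such that $h_\gamma(g,Y)\lesssim R^a$ for all $R$, all charts $g$ and all sets $Y$ at scale $R$. Taking $A_1=A$ shows that $0$ is attainable. If $a$ is attainable, then
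$$\|A(g,Y)\|\lesssim R^{\Gamma-\gamma}|Y|^\theta+R^{a/2}|Y|^{1/2}\le(R^{\Gamma-\gamma}+R^{(a+\alpha)/2})|Y|^\theta.$$
The minimality of $\Gamma$ therefore gives
\begin{equation}\label{lower}
a\ge2\Gamma-\alpha.
\end{equation}
We shall find $c_*>0$ such that $a-c_*$ is attainable whenever $a$ is, which contradicts \eqref{lower}. The number $\gamma$ may deteriorate at each step. What matters is that the gains, denoted by $c$, are independent of $a$ and $\gamma$.

\begin{lemma}\label{core}
Let $\eps,\gamma>0$, let $Y$ be a set at scale $R$, and let $A$ be $A(g,Y)$ or $U(Y)$. There is an operator $A^\flat$ such that
\begin{enumerate}
\item[(i)] $\|A-A^\flat\|\lesssim R^{\Gamma-\gamma_1}|Y|^\theta$, where $\gamma_1=\min(\gamma,\eps\theta/2)$;
\item[(ii)] $\|A^\flat\|_{\HS}^2\le4|Y|h_\gamma(A)$, and each row of $A^\flat$ has squared norm at most $4R^\eps h_\gamma(A)$;
\item[(iii)] $(A^\flat)^*A^\flat\le A^*A$, and $\|1_ZA^\flat\|\le\|1_ZA\|$ for all $Z\subset Y$.
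\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=R^{\Gamma-\gamma}|Y|^\theta$. Let $\Pi,\Pi'$ be the spectral projections of $AA^*$, $A^*A$ for $(4t^2,\infty)$. Then $\Pi A=A\Pi'$ and $\|A-\Pi A\|\le2t$. If $\|A-A_1\|\le t$, then
$$\|\Pi A\|_{\HS}\le\|A_1\|_{\HS}+t(\operatorname{rank}\Pi)^{1/2}\le\|A_1\|_{\HS}+\tfrac12\|\Pi A\|_{\HS}.$$
Hence $\|\Pi A\|_{\HS}^2\le4|Y|h_\gamma(A)$. The set $Z_0$ of rows of $\Pi A$ with squared norm greater than $4R^\eps h_\gamma(A)$ has at most $R^{-\eps}|Y|$ elements. By \eqref{Gamma} and \eqref{discrete},
$$\|1_{Z_0}\Pi A\|\le\|1_{Z_0}A\|\lesssim R^{\Gamma-\eps\theta/2}|Y|^\theta.$$
Take $A^\flat=1_{Y\setminus Z_0}\Pi A$.
\end{proof}

For a set $Y$ at scale $R_1R_2$, put
$$Y_n=\{0\le\eta<R_1:R_1n+\eta\in Y\},\qquad Y'=\{n:Y_n\ne\emptyset\}.$$
The nonempty $Y_n$ are sets at scale $R_1$, and $Y'$ is a set at scale $R_2$. Call $Y$ \emph{uniform} if the sizes of the nonempty $Y_n$ agree up to a factor $2$. Grouping the $Y_n$ by size partitions any $Y$ into $O(\log R_1)$ uniform sets.

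\begin{lemma}\label{propagation}
Let $\eps,\gamma,\vartheta>0$. There is $\gamma'>0$ such that the following holds for large $R=R_1R_2$ with $R_1,R_2\ge R^\vartheta$. Given a chart $g_0$ and a set $Y$ at scale $R$, there are $O(\log R)$ sets $Z_k$ at scale $R_2$ and numbers $p_k(v)\ge0$, $v\in\mathcal P(g_0,R_1)$, such that
\begin{equation}\label{weights}
\sum_kp_k(v)\le m_v,\qquad\sum_{k,v}p_k(v)\lesssim\sum_{n\in Y'}\frac{|Y_n|}{|Y|}h_\gamma(g_0,Y_n).
\end{equation}
Moreover, every chart $g$ on the same interval with $g'/g_0'=1+O(1/R_1)$ satisfies
$$h_{\gamma'}(g,Y)\lesssim R^\eps\sum_{k,v}p_k(v)h_\gamma(g_v,Z_k),\qquad g_v=R_1\,g\circ f_v.$$
\end{lemma}

\begin{proof}
The $g_v$ are charts when $R$ is large. After adding a constant to $g$ we have $|g-g_0|\lesssim1/R_1$.

Suppose first that $Y$ is uniform. For $\xi=R_1n+\eta$, use \eqref{split} with $\xi_0=R_1n$, and replace $g(x_v)\eta$ by $g_0(x_v)\eta$. This gives
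$$A(g,Y)\simeq UV,\qquad U=\bigoplus_{n\in Y'}U_n,\quad V=\bigoplus_vV_v.$$
Here $U_n=U(Y_n)$ is formed with $g_0$, $V_v=A(g_v,Y')$, and the intermediate space is $\ell^2$ on the pairs $(v,n)$. Apply Lemma \ref{core}, with $\gamma/2$ in place of $\gamma$, to every block. We obtain $U^\flat=\bigoplus U_n^\flat$ and $V^\flat=\bigoplus V_v^\flat$. Put
$$N_n=(U_n^\flat)^*U_n^\flat,\qquad P_v=V_v^\flat(V_v^\flat)^*.$$

For later use we insert an arbitrary diagonal unitary $D$ on the intermediate space. Since $|Y'|\max_n|Y_n|\le2|Y|$, Lemma \ref{core} and \eqref{Gamma} give, for some $\gamma_2>0$,
\begin{equation}\label{error}
\|UDV-U^\flat DV^\flat\|\le\|U-U^\flat\|\|V\|+\|U\|\|V-V^\flat\|\lesssim R^{\Gamma-\gamma_2}|Y|^\theta.
\end{equation}
The block structure and the bound on the rows of $V_v^\flat$ give
\begin{equation}\label{HS}
\begin{aligned}
\|U^\flat DV^\flat\|_{\HS}^2&=\sum_{v,n}N_n(v,v)P_v(n,n)\\
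&\le4R^\eps\sum_v\Big(\sum_nN_n(v,v)\Big)h_\gamma(g_v,Y').
\end{aligned}
\end{equation}
Also $N_n(v,v)\le m_v|Y_n|$ by (iii), and $\sum_vN_n(v,v)\lesssim|Y_n|h_\gamma(g_0,Y_n)$ by (ii) and \eqref{discrete}.

For general $Y$, do this on each uniform part $Y^k$, with $D$ the identity. The errors add up to $O(R^{\Gamma-\gamma_2}|Y|^\theta\log R)$. The lemma follows with $\gamma'=\gamma_2/2$, $Z_k=(Y^k)'$ and $p_k(v)=|Y|^{-1}\sum_{n\in Z_k}N_n(v,v)$.
\end{proof}

\subsection*{A gain for most dilations}

\begin{lemma}\label{dilations}
For every $\delta\in(0,1)$ there is $c>0$ with the following property. If $a$ is attainable, then there is $\gamma>0$ such that for large $R$, every chart $g$ and every set $Y$ at scale $R^2$, the set of $\lambda=1+O(1/R)$ with
$$h_\gamma(\lambda g,Y)>R^{2a-c}$$
is covered by $O(R^\delta\log R)$ intervals of length $R^{-2}$.
\end{lemma}

\begin{proof}
Take $R_1=R_2=R$, assume $|g|\le1$, and write $\lambda=1+t/R^2$. Split $Y$ into uniform parts, and split the range of $t$ into $O(1)$ intervals of length $R$. It then suffices to prove the following for uniform $Y$: every $1$-separated set $\mathcal L$ of at least $R^\delta$ points in one such interval contains a $t$ with $h_\gamma(\lambda g,Y)\le R^{2a-c}$.

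Let $c_1,j,\nu$ be given by Lemma \ref{smoothing}. Put
$$c_2=\min\big(c_1/(2j),\,\Gamma\delta/2\big),\qquad\eps=c_2/8.$$
We use the notation of the previous proof, with $g_0=g$ and with a value of $\gamma$ for which $a$ is attained. Put $z_v=g(x_v)$. The terms $(\lambda-1)z_v\eta$ and $(\lambda-1)(g_v(y)-Rz_v)n$ are bounded products of the kind allowed by $\simeq$. Therefore
$$A(\lambda g,Y)\simeq UD_tV,\qquad D_t=\operatorname{diag}\big(e(tz_vn/R)\big),$$
where $U$ and $V$ do not depend on $t$. Let $B_t=U^\flat D_tV^\flat$. By \eqref{HS} and the attainability of $a$,
$$\mathcal H:=\|B_t\|_{\HS}^2=\sum_{v,n}N_n(v,v)P_v(n,n)\lesssim R^{2a+\eps}|Y|.$$
Here we used that Lemma \ref{core} is applied at scale $R$. Put
$$M_U=R^{2\Gamma+\eps}\max_n|Y_n|^{2\theta},\qquad M_V=R^{2\Gamma+\eps}|Y'|^{2\theta}.$$
A positive semidefinite matrix $N$ satisfies $N^2\le\|N\|N$. So by \eqref{Gamma},
\begin{equation}\label{rows}
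\sum_{v'}|N_n(v,v')|^2\lesssim M_UN_n(v,v),\qquad\sum_{n'}|P_v(n,n')|^2\lesssim M_VP_v(n,n).
\end{equation}

Write $\tau=(n-n')/R$. Expanding the trace gives
$$\tr(B_tB_t^*)^2=\sum_{v,v',n,n'}N_n(v,v')P_{v'}(n,n')N_{n'}(v',v)P_v(n',n)\,e\big(t\tau(z_{v'}-z_v)\big).$$
Integrate against $\nu$. Using $2|xy|\le|x|^2+|y|^2$ and the symmetry $(v,n)\leftrightarrow(v',n')$, we obtain
\begin{equation}\label{fourth}
\int\tr(B_tB_t^*)^2d\nu(t)\le\sum_{v,n,n'}|P_v(n,n')|^2\sum_{v'}|N_n(v,v')|^2|\hat\nu_\tau(z_v-z_{v'})|.
\end{equation}

Consider first the terms with $|\tau|<R^{-\delta/4}$. For fixed $n$, the relevant $n'$ form a set $Z\subset Y'$ of diameter at most $2R^{1-\delta/4}$. By Lemma \ref{core}(iii) and \eqref{Gamma} at this smaller scale,
$$\sum_{n'\in Z}|P_v(n,n')|^2\le\|1_ZV_v\|^2P_v(n,n)\lesssim R^{-\Gamma\delta/2}M_VP_v(n,n).$$
By \eqref{rows}, these terms contribute $O(R^{-c_2}M_UM_V\mathcal H)$.

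Now let $|\tau|\ge R^{-\delta/4}$. Put $E_\xi=\operatorname{diag}(e(z_v\xi))$ and
$$\tilde N=\int E_\xi^*N_nE_\xi\,d\nu_\tau^{*j}(\xi).$$
This matrix is positive semidefinite, and its entries are $N_n(v,v')\hat\nu_\tau(z_v-z_{v'})^j$. Since $N_n\le U_n^*U_n$, Lemma \ref{smoothing} and \eqref{discrete} give
$$\|\tilde N\|\le\|U(Y_n*\nu_\tau^{*j})\|^2\lesssim R^{-c_1}M_U.$$
It follows that
$$\sum_{v'}|N_n(v,v')|^2|\hat\nu_\tau(z_v-z_{v'})|^{2j}=\tilde N^2(v,v)\lesssim R^{-c_1}M_UN_n(v,v).$$
By H\"older's inequality and \eqref{rows}, the inner sum in \eqref{fourth} is $O(R^{-c_1/(2j)}M_UN_n(v,v))$. Summing in $n'$ with \eqref{rows}, we see that these terms also contribute $O(R^{-c_2}M_UM_V\mathcal H)$.

Hence some $t\in\mathcal L$ satisfies $\tr(B_tB_t^*)^2\lesssim R^{-c_2}M_UM_V\mathcal H$. Split $B_t$ according to whether the squared singular values exceed $R^{-c_2/2}M_UM_V$. The lower part has norm $O(R^{2\Gamma-c_2/8}|Y|^\theta)$. The upper part has squared Hilbert--Schmidt norm
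$$\lesssim R^{-c_2/2}\mathcal H\lesssim R^{2a-3c_2/8}|Y|.$$
Together with \eqref{error}, this proves the claim with $c=c_2/4$ and a sufficiently small $\gamma$.
\end{proof}

\subsection*{A gain for most charts}
For charts on the same interval whose derivatives have the same sign, put $d(g,\tilde g)=\|\log(g'/\tilde g')\|_\infty$. Call a finite family of such charts \emph{$R$-spread} if any two of its members come from companion words and satisfy
$$R^{-3/2}\lesssim d(g,\tilde g)\lesssim R^{-1}.$$

\begin{lemma}\label{charts}
For every $\delta\in(0,1)$ there is $c>0$ with the following property. If $a$ is attainable, then there is $\gamma>0$ such that
$$\frac1{|\mathcal G|}\sum_{g\in\mathcal G}h_\gamma(g,Y)\lesssim R^{3a-c}$$
for large $R$, every $R$-spread family $\mathcal G$ with $|\mathcal G|\ge R^\delta$, and every set $Y$ at scale $R^3$.
\end{lemma}

\begin{proof}
Fix $g_0\in\mathcal G$ and $R_1\approx R^{\sigma/2}$. Apply Lemma \ref{propagation} to the splitting $R^3=R_1\cdot(R^3/R_1)$. Then apply it to each resulting term, with base chart $(g_0)_v$ and the splitting $R^3/R_1=(R/R_1)\cdot R^2$. Given small $\eps,\gamma_0>0$, we obtain $\gamma>0$ such that
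\begin{equation}\label{twice}
h_\gamma(g,Y)\lesssim R^\eps\sum_\iota p_\iota h_{\gamma_0/2}(g_\iota,Z_\iota),\quad\forall g\in\mathcal G.
\end{equation}
Each index $\iota$ specifies a word $vw$, with $v\in\mathcal P(g_0,R_1)$ and $|I_{vw}|\approx1/R$, and $g_\iota=R\,g\circ f_{vw}$. The weights $p_\iota$ and the sets $Z_\iota$, which are at scale $R^2$, do not depend on $g$. By \eqref{weights} and \eqref{lower},
\begin{equation}\label{spreadweights}
\sum_\iota p_\iota\lesssim R^a,\qquad\sum_{\iota\text{ with given }v}p_\iota\lesssim R_1^{-\alpha}(R/R_1)^a\lesssim R^{a-\sigma\Gamma}.
\end{equation}

Pick $x_\iota\in I_{vw}$ and put $\lambda_\iota(g)=g'(x_\iota)/g_0'(x_\iota)=1+O(1/R)$. By Lemma \ref{geometry}, $\log(g'/g_0')$ has derivative $O(1/R)$, so it varies by $O(R^{-2})$ on $I_{vw}$. Hence
$$g_\iota=\lambda_\iota(g)(g_0)_\iota+\text{const}+O(R^{-2}),$$
and therefore
$$h_{\gamma_0/2}(g_\iota,Z_\iota)\lesssim h_{\gamma_0}(\lambda_\iota(g)(g_0)_\iota,Z_\iota).$$
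Put $\delta_1=\frac13\min(\delta,\sigma\Gamma)$, and let $c_1$ be the gain in Lemma \ref{dilations} for $\delta_1$. If $\gamma_0$ is small enough, the right side is always $O(R^{2a})$, because $\lambda_\iota(g)(g_0)_\iota$ is a chart. It is at most $R^{2a-c_1}$ unless $\lambda_\iota(g)$ lies in one of $O(R^{\delta_1}\log R)$ exceptional intervals of length $R^{-2}$.

Let $\phi_\iota$ be the proportion of $g\in\mathcal G$ for which $\lambda_\iota(g)$ is exceptional. Let $\chi_\iota$ be the proportion of pairs $(g,\tilde g)$ with $|\lambda_\iota(g)-\lambda_\iota(\tilde g)|\le R^{-2}$. The Cauchy--Schwarz inequality gives $\phi_\iota^2\lesssim\chi_\iota R^{\delta_1}\log R$.

If a pair $g\ne\tilde g$ is counted by $\chi_\iota$, then
$$|\log(g'/\tilde g')(x_\iota)|\lesssim R^{-2}\lesssim R^{-1/2}d(g,\tilde g).$$
For a fixed pair, Lemma \ref{geometry} confines $x_\iota$ to $O(1)$ intervals of length $R^{-\sigma/2}$, and so leaves $O(1)$ choices of $v$. The pairs with $g=\tilde g$ have proportion at most $R^{-\delta}$. By \eqref{spreadweights},
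$$\sum_\iota p_\iota\chi_\iota\lesssim R^{a-\sigma\Gamma}+R^{a-\delta}\lesssim R^{a-3\delta_1}.$$
Another application of Cauchy--Schwarz gives $\sum p_\iota\phi_\iota\lesssim R^{a-\delta_1/2}$. The average of \eqref{twice} is therefore $O(R^{3a+\eps}(R^{-c_1}+R^{-\delta_1/2}))$. Take $c=\eps=\frac12\min(c_1,\delta_1/2)$.
\end{proof}

\begin{lemma}\label{pigeonhole}
There are $\delta\in(0,1)$ and $C_0\ge1$ such that the following holds for large $R_0$. Let $g$ be a chart, and let $\mathcal V\subset\mathcal P(g,R_0)$ have at least $R_0^\Gamma$ elements. Then $\{g_v:v\in\mathcal V\}$ contains an $R$-spread family of at least $R^\delta$ charts, for some $R_0^{1/C_0}\le R\le R_0^{C_0}$.
\end{lemma}

\begin{proof}
At the cost of a factor $O(\log R_0)$, we may assume that the words of the $g_v$ are pairwise companions and that the $g_v'$ have the same sign. The longest common suffix $w$ of the words of $g_v$ and $g_{\tilde v}$ is a suffix of $v$, so $|I_w|\gtrsim1/R_0$. By Lemma \ref{geometry},
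\begin{equation}\label{separated}
d(g_v,g_{\tilde v})\gtrsim R_0^{-1/\sigma}\quad\text{for }v\ne\tilde v.
\end{equation}

By \eqref{suffix}, the function $\log|g_v'|$ is determined up to an error $1/\rho$ by the last $O(\log\rho)$ letters of its word and by its approximate value at one point. So the family splits into $O(\rho^{C_1})$ parts of diameter at most $1/\rho$, for some constant $C_1$. With $\rho_0=R_0^{\Gamma/(2C_1)}$, one part of diameter at most $1/\rho_0$ has at least $R_0^{\Gamma/3}$ members.

Put $\rho_{i+1}=\rho_i^{3/2}$. Fix $k$, independent of $R_0$, such that $\rho_k\ge R_0^{2/\sigma}$. Given a part of diameter at most $2/\rho_i$, choose a maximal $1/\rho_{i+1}$-separated subset of it. If this subset has fewer than $R_0^{\Gamma/(4k)}$ members, pass to the most populated ball of radius $1/\rho_{i+1}$ about one of them. This cannot happen $k$ times, since the last part would have at least $R_0^{\Gamma/12}$ members, contrary to \eqref{separated}. So for some $i<k$ the separated subset has at least $R_0^{\Gamma/(4k)}$ members. It is $R$-spread with $R\approx\rho_i$.
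\end{proof}

\subsection*{Completion of the proof}
Let $\delta,C_0$ be as in Lemma \ref{pigeonhole}. Let $c$ be the gain in Lemma \ref{charts} for this $\delta$, and put $c'=c/(2C_0)$. Let $a$ be attainable. Every large power of two can be written as $R_0S$ with $R_0^{4C_0}\le S\lesssim R_0^{4C_0}$.

We claim that there is $\gamma>0$ such that, for large $R_0$, every chart $g$ and every set $Z$ at scale $S$,
\begin{equation}\label{few}
\#\{v\in\mathcal P(g,R_0):h_\gamma(g_v,Z)>S^aR_0^{-c'}\}<R_0^\Gamma.
\end{equation}
Let $\mathcal G$ be any $R$-spread family with $|\mathcal G|\ge R^\delta$ and $R_0^{1/C_0}\le R\le R_0^{C_0}$. For each $\tilde g\in\mathcal G$, apply Lemma \ref{propagation} with base chart $\tilde g$ and the splitting $S=R^3\cdot(S/R^3)$. Use the attainability of $a$ at scale $S/R^3$, and then the second bound in \eqref{weights}. For any small $\eps,\gamma_0>0$ this gives $\gamma>0$ with
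$$h_\gamma(\tilde g,Z)\lesssim S^\eps(S/R^3)^a\sum_{n\in Z'}\frac{|Z_n|}{|Z|}h_{\gamma_0}(\tilde g,Z_n),$$
where the $Z_n$ are the pieces of $Z$ at scale $R^3$. By Lemma \ref{charts}, the average of the right side over $\mathcal G$ is $O(S^{a+\eps}R^{-c})$. This is less than $S^aR_0^{-c'}$ if $\eps$ is small and $R_0$ is large. Thus the charts counted in \eqref{few} contain no such family, and \eqref{few} follows from Lemma \ref{pigeonhole}.

Finally, let $Y$ be a set at scale $R_0S$, and apply Lemma \ref{propagation} to the splitting $R_0\cdot S$. The weights have total mass $O(R_0^a)$, and each is $O(R_0^{-\alpha})$. Using \eqref{few} for each of the $O(\log R_0)$ sets given by that lemma, we find for every $\eps>0$ a $\gamma'>0$ such that
$$h_{\gamma'}(g,Y)\lesssim(R_0S)^\eps S^a\big(R_0^{a-c'}+R_0^{\Gamma-\alpha}\log R_0\big).$$
By \eqref{lower}, $\Gamma-\alpha\le a-\Gamma$. Hence $a-c_*$ is attainable, where
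$$c_*=\frac{\min(c',\Gamma)}{2(4C_0+1)}$$
does not depend on $a$. Starting from $a=0$, finitely many steps contradict \eqref{lower}. Therefore $\Gamma=0$. \qed

\section*{Proof of Theorem \ref{main}}
Since $\Gamma=0$, duality in \eqref{weighted} bounds $A(g,\Z\cap[0,R))$ from $L^2(\mu_b)$ to $\ell^{2/\alpha}$ by $O(R^\eps)$. Modulating $f$ and integrating over translates of $\Z$, we obtain
\begin{equation}\label{critical}
\Big\|\int e(g(x)\xi)f(x)d\mu_b(x)\Big\|_{L^{2/\alpha}(I)}\lesssim R^\eps\|f\|_{L^2(\mu_b)}
\end{equation}
for every chart $g$ and every interval $I$ of length $O(R)$.

To remove the factor $R^\eps$ we need some $\beta>0$ such that
\begin{equation}\label{decay}
|\hat\mu(\xi)|^2\lesssim|\xi|^{-\beta}.
\end{equation}
This is known for Patterson--Sullivan measures \cite{BD} and for full shifts \cite{SS}. To cover all cases, we deduce it from \eqref{critical} by a linearization argument of the type used in \cite{BKS}.

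Let $|\xi|\approx R^5$, and let $u,v$ run over the minimal words whose intervals have length at most $1/(2R^2)$. On $I_v$, the phase $\xi f_u$ is affine up to $O(1/R)$, and $\varrho_u$ is constant up to a factor $1+O(R^{-c})$. By \eqref{gibbs},
$$|\hat\mu(\xi)|\lesssim R^{-c}+\sum_{u,v}m_um_v|F_v(z_{uv})|,$$
where $v$ starts with the last letter of $u$, and
$$F_v(z)=m_v^{-1}\int_{I_v}e(zR^2(x-x_v))d\mu(x),\qquad z_{uv}=-\xi R^{-2}f_u'(x_v).$$
Note that $|z_{uv}|\approx R$. The functions $F_v$ are uniformly bounded and Lipschitz, and \eqref{critical} applies to them. So for any $\kappa>0$, the set of $|z|\lesssim R$ with $|F_v(z)|>R^{-\kappa}$ is covered by $O(R^{4\kappa/\alpha})$ unit intervals.

Split the words $u$ into $O(\log R)$ classes of companions. We claim that, in each class,
\begin{equation}\label{collision}
\sum_{u,\tilde u,v:\ |z_{uv}-z_{\tilde uv}|\le1}m_um_{\tilde u}m_v\lesssim R^{-\alpha\sigma/2}.
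\end{equation}
For fixed $u$, the words $\tilde u$ that share with $u$ a suffix $w$ with $|I_w|\le R^{-\sigma/2}$ have total mass $O(R^{-\alpha\sigma/2})$, by \eqref{gibbs} and \eqref{frostman}. For any other $\tilde u$, Lemma \ref{geometry} shows that $\psi=\log|f_u'/f_{\tilde u}'|$ has $\|\psi\|_\infty\gtrsim R^{-1/2}$. The condition in \eqref{collision} implies $|\psi(x_v)|\lesssim1/R$, which confines $x_v$ to $O(1)$ intervals of length $R^{-\sigma/2}$. These $v$ have total mass $O(R^{-\alpha\sigma/2})$, and \eqref{collision} follows. The Cauchy--Schwarz inequality now gives
$$|\hat\mu(\xi)|\lesssim R^{-c}+R^{-\kappa}+R^{2\kappa/\alpha-\alpha\sigma/4}\log R.$$
Choosing $\kappa$ small proves \eqref{decay}.

We finish with Tomas's dyadic decomposition. Let $p_0'=2/\alpha$. Taking affine charts in \eqref{critical}, summing over $b$ and dualizing, we get
$$\|\hat f\|_{L^2(\mu)}\lesssim R^\eps\|f\|_{p_0}$$
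whenever $f$ is supported in an interval of length $R$. Let $\varphi\in C_c^\infty(-1,1)$ equal $1$ near $0$, and put $k_R=\check\mu\,\varphi(\cdot/R)$, where $\check\mu(\xi)=\hat\mu(-\xi)$. Cut $f_1,f_2$ into pieces supported on intervals of length $R$. Only neighboring pieces interact in $\langle k_R*f_1,f_2\rangle$, and $\varphi$ is an absolutely convergent integral of characters. Since $p_0\le2$, it follows that
$$|\langle k_R*f_1,f_2\rangle|\lesssim R^{2\eps}\|f_1\|_{p_0}\|f_2\|_{p_0}.$$
By \eqref{decay}, convolution with $k_{2R}-k_R$ maps $L^1$ to $L^\infty$ with norm $O(R^{-\beta/2})$. Let $1\le p<p_0$ and take $\eps$ small. By interpolation, the norm of this convolution from $L^p$ to $L^{p'}$ is bounded by a negative power of $R$. Summing over $R$ gives
$$\|\hat f\|_{L^2(\mu)}^2=\langle\check\mu*f,f\rangle\lesssim\|f\|_p^2.$$
This is the case $q=2$. The case $q<2$ follows by H\"older's inequality, and the case $q>2$ by interpolation with the trivial bound from $L^1$ to $L^\infty(\mu)$. \qed

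\section*{Appendix}
On an analytic Cantor set of dimension $s$ one has $0<s<1$. The $s$-dimensional Hausdorff measure is comparable to the Gibbs measure of $-s\log|T'|$, and it satisfies
\begin{equation}\label{AD}
\mu(B(x,r))\approx r^s,\quad\forall x\in K,\ 0<r<1
\end{equation}
(cf. \cite{PT}, Chapter 4). Corollary \ref{cor} and Remark (i) therefore follow from Theorem \ref{main} and the next two propositions.

\begin{proposition}
The sets in Corollary \ref{cor} (a) and (b) are nonlinear analytic Cantor sets.
\end{proposition}

\begin{proof}
In case (a), let $I\subset(0,1)$ be the convex hull of $K$. Take $I_b=1/(b+I)$ and $T(x)=1/x-b$ on $I_b$.

In case (b), the generators and their inverses $\gamma_i$ map the exterior of an interval $J_{\bar i}$ onto the interior of an interval $J_i$, where the $J_i$ are disjoint and compact and $\gamma_{\bar i}=\gamma_i^{-1}$. Take as letters the pairs $(i,i')$ with $i'\ne\bar i$, and put $I_{(i,i')}=\gamma_i(J_{i'})$ and $T=\gamma_i^{-1}$ on this interval. The expansion property is proved in \cite{BD}, Section 2.

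In both cases $f_u$ is a M\"obius map, so $H_u(y)=-2/(y-y_u)$, where $y_u=f_u^{-1}(\infty)$. This formula passes to left-infinite words $u=\dots b_{-2}b_{-1}b_0$. In case (a),
$$y_u=-[b_{-1};b_{-2},b_{-3},\dots].$$
In case (b), if $b_{-k}=(i_k,i_{k-1})$, then $y_u=\lim_k\gamma_{i_1}^{-1}\cdots\gamma_{i_k}^{-1}(\infty)$ is the point of $K$ with code $\bar i_1\bar i_2\dots$. In either case $y_u$ and $b_0$ determine $u$, which gives \eqref{N}.
\end{proof}

The following is a variant of the necessary conditions in the appendix of \cite{Ch}.

\begin{proposition}\label{sharp}
If \eqref{restriction} holds, then \eqref{frostman} holds with $\alpha=q/p'$. If in addition $\mu$ satisfies \eqref{AD} on its support, with $0<s<1$, then $p'\ge q/s$ and $p'>2/s$.
\end{proposition}

\begin{proof}
Let $\hat f$ be a standard bump function equal to $1$ on $B(x,r)$. Then $\mu(B(x,r))^{1/q}\lesssim r^{1/p'}$. This proves the first claim, and under \eqref{AD} it gives $p'\ge q/s$.

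By duality, \eqref{restriction} implies $\hat\mu\in L^{p'}$. Suppose $p'\le2/s$. Then $\hat\mu\in L^{2/s}$, since $\hat\mu$ is bounded. H\"older's inequality, applied outside a large fixed interval, gives $\int_{-R}^R|\hat\mu|^2=o(R^{1-s})$. On the other hand, the positivity of the Fej\'er kernel and \eqref{AD} give
$$\int_{-R}^R|\hat\mu|^2\gtrsim R\,(\mu\times\mu)\{|x-y|\le1/(2R)\}\gtrsim R^{1-s},$$
which is a contradiction.
\end{proof}

\section*{Additional remarks}
(i) The proof of Theorem \ref{local} uses no Fourier decay, and any positive $\beta$ suffices for Theorem \ref{main}. In particular, we do not show that these measures are Salem measures.

(ii) We leave open the line $p'=q/s$, $q>2$, for Hausdorff measure. For Gibbs measures that are not Ahlfors regular, we also leave open the endpoint and the optimal range when $q<2$.

\end{document}
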